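\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\J}{\mathcal J}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ehk}{e_{HK}}

\title[Dual F-signature and rational singularities]{Dual F-signature and the volume of rational singularities}
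\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a normalized volume to the canonical module of a complex singularity. It determines the dual $F$-signature of the reductions modulo large primes, up to a factor depending only on the dimension. In particular, a normal Cohen--Macaulay singularity is rational if and only if these dual $F$-signatures stay bounded away from zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a $d$-dimensional reduced $F$-finite Cohen--Macaulay local ring of characteristic $p>0$ whose residue field is perfect, and let $\omega_R$ be its canonical module. For $q=p^e$, let $b_q$ be the largest $n$ for which $F^e_*\omega_R$ maps onto $\omega_R^{\oplus n}$. Sannai \cite{San} introduced the \emph{dual $F$-signature} $s(\omega_R)=\limsup b_q/q^d$. He showed that it equals $1$ exactly for regular rings and, building on Hochster and Yao \cite{HoY}, that it is positive exactly for $F$-rational rings. Smirnov and Tucker \cite{ST1} proved that the limit exists and expressed it through Hilbert--Kunz multiplicities. For Gorenstein rings it is the $F$-signature $s(R)$.

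By theorems of Smith \cite{Sm}, Hara \cite{Ha} and Mehta--Srinivas \cite{MS}, a complex singularity is rational if and only if its reductions modulo large primes are $F$-rational. So a rational singularity produces a positive number $s(\omega)$ for each large prime. These theorems do not say whether the numbers tend to zero, nor what they measure in characteristic zero.

For the $F$-signature of klt singularities, the first question was raised by Carvajal-Rojas, Schwede and Tucker \cite{CRST}. After partial results in \cite{TY,LP}, uniform positivity was recently proved by Ajit--Apsley \cite{AA} and by Luo--Polstra \cite{LuP}. For the second question, the expected answer is Li's normalized volume $\hvol(R)$ \cite{Li}, up to dimensional constants; see \cite{LP,XZ2}. The dual $F$-signature under reduction modulo $p$ is considered in \cite{ST2}, as an application of a transformation inequality for finite maps.

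A rational singularity need not be $\mathbb Q$-Gorenstein or of klt type. For a cone over an Enriques surface, or a rational surface singularity that is not a quotient singularity, the reductions modulo large primes have $F$-signature zero, so the results on klt singularities do not apply. In this paper we answer both questions for all rational singularities. We first need a volume.

By a \emph{complex singularity} we mean the local ring $(R,\m)$ of a closed point on a normal Cohen--Macaulay complex variety of dimension $d\ge2$. For an ideal $\fa\ne0$, take a log resolution $\pi\colon Y\to\Spec R$ with $\fa\mathcal O_Y=\mathcal O_Y(-G)$. The \emph{multiplier module} is
\[
\J(\omega_R,\fa^t)=\pi_*\omega_Y(-\lfloor tG\rfloor)\subseteq\omega_R .
\]
We write $e(\fa)$ for the multiplicity, $\ell$ for the length and $\mu$ for the minimal number of generators.

\begin{defi}
The \emph{dual normalized volume} of a complex singularity $R$ is
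\[
\hvol(\omega_R)=\inf_{\fa,\,t}\ \frac{t^d\,e(\fa)}{\mu\bigl(\omega_R/\J(\omega_R,\fa^t)\bigr)},
\]
where $\fa$ is $\m$-primary, $t>0$, and $\J(\omega_R,\fa^t)\ne\omega_R$.
\end{defi}

Choose a model of $R$ over a finitely generated subring $A\subset\C$, and let $R_\xi$ be the reduction at a closed point $\xi\in\Spec A$. Limits in $\xi$ are taken along the dense open subsets of $\Spec A$ (see Section 2). If $R$ is defined over a number field, they are the usual limits as $p\to\infty$.

\begin{thm}\label{main}
Let $R$ be a complex singularity of dimension $d$. Then the following hold.
\begin{enumerate}
\item We have
\[
\frac{\hvol(\omega_R)}{d!\,d^d}\ \le\ \liminf_\xi s(\omega_{R_\xi})\ \le\ \limsup_\xi s(\omega_{R_\xi})\ \le\ \frac{\hvol(\omega_R)}{d!}.
\]
\item The following are equivalent.
\begin{enumerate}
\item $R$ is a rational singularity.
\item $\hvol(\omega_R)>0$.
\item $\liminf_\xi s(\omega_{R_\xi})>0$.
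\item $\limsup_\xi s(\omega_{R_\xi})>0$.
\end{enumerate}
\item If $R$ is Gorenstein and rational, then $\hvol(\omega_R)=\hvol(R)$.
\item The constant in the upper bound of (1) is optimal in every dimension.
\end{enumerate}
\end{thm}

The constants do not involve the multiplicity or the Cohen--Macaulay type. This matters, because neither is bounded in terms of $d$ and $\hvol(\omega_R)$; see Example \ref{ver}.

The same method estimates each individual drop of Hilbert--Kunz multiplicity from a parameter ideal, whether or not the singularity is rational.

\begin{thm}\label{drop}
Let $R$ be a complex singularity, $Q$ a parameter ideal, and $I\supseteq Q$ a proper ideal. Put
\[
v(Q,I)=\inf\{\,t^de(\fa)\mid \fa \text{ is $\m$-primary},\ t>0,\ I\cdot\J(\omega_R,\fa^t)\subseteq Q\omega_R\,\}
\]
and $\delta_\xi=\ehk(Q_\xi)-\ehk(I_\xi)$. Then
\[
\frac{v(Q,I)}{d!\,d^d}\le\liminf_\xi\delta_\xi\le\limsup_\xi\delta_\xi\le\frac{v(Q,I)}{d!}.
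\]
Moreover, $v(Q,I)=0$ if and only if $I\cdot\pi_*\omega_Y\subseteq Q\omega_R$ for a resolution $\pi\colon Y\to\Spec R$.
\end{thm}

We give two applications. The first is a gap at zero that does not depend on the characteristic.

\begin{cor}\label{gap}
Given $n$ and $D$, there are $p_0$ and $\varepsilon>0$ with the following property. Let $k$ be a finite field of characteristic $p\ge p_0$, and let $R$ be the local ring at the origin of a subscheme of $\mathbb A^n_k$ defined by polynomials of degree at most $D$. If $R$ is $F$-rational, then $s(\omega_R)\ge\varepsilon$.
\end{cor}

The second concerns characteristic zero only. Part (1) is a multiplicity inequality of the kind proved for smooth points in \cite{dFEM}. Part (2) is a quantitative form of Elkik's theorem \cite{El} that rational singularities deform.

\begin{cor}\label{zero}
Let $R$ be a complex singularity of dimension $d$.
\begin{enumerate}
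\item If $R$ is rational, then for every $\m$-primary ideal $\fa$ and every $t>0$,
\[
t^de(\fa)\ \ge\ d^{-d}\,\hvol(\omega_R)\cdot\ell\bigl(\omega_R/\J(\omega_R,\fa^t)\bigr).
\]
\item If $d\ge3$, $0\neq f\in\m$ and $R/fR$ is normal, then
$\hvol(\omega_R)\ge d(d-1)^{1-d}\,\hvol(\omega_{R/fR})$.
\end{enumerate}
\end{cor}

\begin{rem}
The difficulty is the lower bound. The ideals $I_e$ that compute $s(\omega)$ in characteristic $p$ have colength of order $q^d$, so they do not come from characteristic zero. However, they are stable under differential operators. We deduce that a fixed power $I_e^N$ is close to the Frobenius power of an ideal whose colength is bounded independently of $p$ and $e$ (Proposition \ref{key}). Such ideals form a bounded family, and they lift to characteristic zero.

Several ingredients have known models. In a regular ring, an ideal stable under all $R^q$-linear operators is a Frobenius power; this is Cartier descent, as used in \cite{BMS}. Lemma \ref{descent} is an approximate version for singular rings. Approximation by roots of high powers is modelled on the use of multiplier ideals in \cite{ELS}. Hilbert schemes were used for normalized volumes by Blum and Liu \cite{BL}. In a fixed characteristic, Liu and Pande \cite{LP} compare the $F$-signature with a Frobenius volume.
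\end{rem}

\begin{rem}
For Gorenstein rings, the implication (a)$\Rightarrow$(c) of Theorem \ref{main}(2) is a case of the theorem of \cite{AA,LuP}. We do not use that theorem. We do not prove that $\lim_\xi s(\omega_{R_\xi})$ exists, and we do not expect our lower constant to be optimal. See Section 4.
\end{rem}

\section{Preliminaries}

In this section, a ring of characteristic $p$ is the local ring $(R,\m)$ of a rational point on a normal Cohen--Macaulay variety of dimension $d$ over a finite field $k$. We write $q=p^e$ and $\omega=\omega_R$. For a parameter ideal $Q$ and a proper ideal $I\supseteq Q$, put
\[
\delta(Q,I)=\ehk(Q)-\ehk(I)=\lim_{q\to\infty}\frac{\ell(I^{[q]}/Q^{[q]})}{q^d}.
\]
We begin with the results of Smirnov and Tucker that we need.

\begin{thm}[\cite{ST1}]\label{ST}
Let $Q$ be any parameter ideal of $R$.
\begin{enumerate}
\item $\delta(Q,I)\ge s(\omega)\,\ell(I/Q)$ for every proper ideal $I\supseteq Q$. Equality holds for some $I$ with $Q\subsetneq I\subseteq Q:\m$, provided $Q\neq\m$.
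\item $s(\omega)$ is unchanged by a finite extension of $k$.
\item $s(\omega_R)\ge s(\omega_{R/fR})$ for every nonzero $f\in\m$.
\end{enumerate}
\end{thm}

The module $\omega/Q\omega$ is the Matlis dual of $R/Q$. Hence the maps
\begin{equation}\label{dual}
I\mapsto W=Q\omega:_\omega I,\qquad W\mapsto I=Q\omega:_RW
\end{equation}
are inverse bijections between the ideals containing $Q$ and the submodules of $\omega$ containing $Q\omega$. We have $\ell(I/Q)=\ell(\omega/W)$, and $\m I\subseteq Q$ if and only if $\m\omega\subseteq W$. The same holds for complex singularities.

Next we recall $\fa^t$-tight closure \cite{HY}. We have $I\subseteq Q^{*\fa^t}$ if there is $c_0\ne0$ such that
\[
c_0\,\fa^{\lceil tq\rceil}I^{[q]}\subseteq Q^{[q]}\qquad\text{for all }q\gg0.
\]
The test module $\tau(\omega,\fa^t)\subseteq\omega$ is the annihilator of the $\fa^t$-tight closure of zero in $H^d_\m(R)$, for the pairing $\omega\times H^d_\m(R)\to H^d_\m(\omega)$. Since $R$ is Cohen--Macaulay, $R/Q^{[q]}$ embeds in $H^d_\m(R)$, compatibly with Frobenius. Therefore
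\begin{equation}\label{crit}
I\subseteq Q^{*\fa^t}\iff I\cdot\tau(\omega,\fa^t)\subseteq Q\omega .
\end{equation}

We also need the following standard form of the Brian\c con--Skoda theorem. A bar denotes integral closure.

\begin{lem}\label{BS}
Let $\fc$ be an $\m$-primary ideal. There is $c_0\ne0$ such that $c_0\,\overline{\fc^{dq}}\subseteq\fc^{[q]}$ for all $q$.
\end{lem}

\begin{proof}
The ring $R'=R[X]_{\m R[X]}$ is faithfully flat over $R$ and has infinite residue field. So $\fc R'$ has a reduction $J$ with $d$ generators. As $R'$ is analytically unramified, there is $n_0$ with $\overline{J^{n+n_0}}\subseteq J^n$ for all $n$. Then
$\fc^{n_0}\,\overline{\fc^{dq}}\subseteq J^{dq}\subseteq J^{[q]}\subseteq\fc^{[q]}R'$.
Take $0\neq c_0\in\fc^{n_0}$ and contract to $R$.
\end{proof}

Now let $R$ be a complex singularity. A \emph{model} of $R$ is an affine scheme $X_A$ of finite type over a finitely generated subring $A\subset\C$, together with a section, such that $R$ is the local ring of $X_A\otimes_A\C$ at the section. For a closed point $\xi\in\Spec A$, let $(R_\xi,\m_\xi)$ be the local ring of the fibre at the section. For all $\xi$ in a dense open subset, $R_\xi$ is normal and Cohen--Macaulay of dimension $d$. For a real function $g$ on the closed points, put
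\[
\liminf_\xi g(\xi)=\sup_U\,\inf_{\xi\in U}g(\xi),\qquad
\limsup_\xi g(\xi)=\inf_U\,\sup_{\xi\in U}g(\xi),
\]
where $U$ runs over the dense open subsets of $\Spec A$. We say that a statement holds \emph{for general $\xi$} if it holds at all closed points of some such $U$.

If $A\subseteq A'$, then the image of a dense open subset of $\Spec A'$ contains a dense open subset of $\Spec A$. All the invariants that we consider are unchanged by finite extensions of the ground field. So we may enlarge and localize $A$ freely, and the limits do not depend on the model. By generic freeness, multiplicities of $\m$-primary ideals, lengths and numbers of generators of modules, and the truth or failure of an inclusion of submodules are preserved for general $\xi$.

The following theorem of Hara and Yoshida extends the results of \cite{Sm,Ha,MS} to pairs. We state it in the Matlis dual form.

\begin{thm}[{\cite[Theorem 6.9]{HY}}]\label{HYthm}
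Let $R$ be a complex singularity, $\fa\ne0$ an ideal, and $t>0$ a rational number. Then $\tau(\omega_{R_\xi},\fa_\xi^t)=\J(\omega_R,\fa^t)_\xi$ for general $\xi$.
\end{thm}

The open set in this theorem depends on $\fa$ and $t$. Finally, we recall Izumi's theorem.

\begin{thm}[\cite{Re,HS}]\label{izumi}
Let $R$ be a complex singularity and $E$ a prime divisor over $\Spec R$ with centre $\m$. There is a constant $C$ such that $\ord_E(f)\le Cn$ for all $n\ge1$ and all $f\notin\m^{n+1}$.
\end{thm}

\section{The dual normalized volume}

We first settle the positivity of the volume.

\begin{prop}\label{pos}
Let $R$ be a complex singularity and $\pi\colon Y\to\Spec R$ a resolution. There is $\varepsilon>0$ such that $\J(\omega_R,\fa^t)=\pi_*\omega_Y$ whenever $\fa$ is $\m$-primary and $t^de(\fa)<\varepsilon$.
\end{prop}

\begin{proof}
The module $\pi_*\omega_Y$ does not depend on the resolution, so we may assume that $\pi$ is a projective log resolution of $\m$. Let $E_1,\dots,E_r$ be the components of the closed fibre, and let $H$ be a $\pi$-very ample divisor. The constants $C_i$ below depend only on these data.

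Let $n$ be the largest integer with $\fa\subseteq\m^n$, and take $f\in\fa\setminus\m^{n+1}$. Write $\Div_Y(f)=\sum a_iE_i+D$, where $D$ contains no $E_i$. Theorem \ref{izumi} gives $a_i\le C_1n$. For a closed point $y\in E_j$ we have
\[
\mult_yD\le\mult_y(D|_{E_j})\le(D\cdot E_j\cdot H^{d-2})=-\sum_ia_i\,(E_i\cdot E_j\cdot H^{d-2})\le C_2n.
\]
So $\Div_Y(f)$ has multiplicity at most $C_3n$ at every closed point of $Y$. If $tn<1/C_3$, the multiplier ideal of $t\Div_Y(f)$ on $Y$ is trivial by \cite[Proposition 9.5.13]{Laz}. In that case
\[
\pi_*\omega_Y=\J(\omega_R,f^t)\subseteq\J(\omega_R,\fa^t)\subseteq\pi_*\omega_Y.
\]
Since $e(\fa)\ge n^d$, we can take $\varepsilon=C_3^{-d}$.
\end{proof}

From here through Proposition \ref{key}, $R$ is a ring of characteristic $p$ as in Section 2. We fix a parameter ideal $Q$ and a proper ideal $I\supseteq Q$, and put
\[
I_e=Q^{[q]}:I^{[q]}.
\]
Note that $Q^{[q]}\subseteq I_e$ and $I_e^{[p]}\subseteq I_{e+1}$. We will often use the identity
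\begin{equation}\label{colon}
\ell(R/J)=\ell(R/(J:g))+\ell(R/(J,g)),
\end{equation}
valid for an $\m$-primary ideal $J$ and $g\in R$.

\begin{lem}\label{length}
$\delta(Q,I)=\lim_{q\to\infty}\ell(R/I_e)/q^d$.
\end{lem}

\begin{proof}
The Matlis dual of $I^{[q]}/Q^{[q]}$ is $\omega/N_e$, where $N_e=Q^{[q]}\omega:_\omega I^{[q]}$. Thus $\omega/N_e$ has length $\ell(I^{[q]}/Q^{[q]})$ and annihilator $I_e$. Choose $0\ne\eta\in\omega$ and $c_1\ne0$ with $c_1\omega\subseteq R\eta$. The module $M=\omega/R\eta$ has dimension less than $d$, so
\[
\ell(\omega/N_e)\le\ell(\omega/I_e\omega)\le\ell(R/I_e)+\ell(M/Q^{[q]}M)=\ell(R/I_e)+O(q^{d-1}).
\]
For the converse, let $I'=N_e:_R\eta$. Then $R/I'$ embeds in $\omega/N_e$, and $c_1I'\subseteq I_e$. By \eqref{colon},
\[
\ell(R/I_e)\le\ell(R/I')+\ell(R/(Q^{[q]},c_1))\le\ell(\omega/N_e)+O(q^{d-1}).\qedhere
\]
\end{proof}

\begin{prop}\label{upper}
If $\fa$ is $\m$-primary and $I\subseteq Q^{*\fa^t}$, then $\delta(Q,I)\le t^de(\fa)/d!$.
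\end{prop}

\begin{proof}
For some $c_0\ne0$ we have $\fa^{\lceil tq\rceil}\subseteq I_e:c_0$ for $q\gg0$. By \eqref{colon}, $\ell(R/I_e)\le\ell(R/\fa^{\lceil tq\rceil})+O(q^{d-1})$. Now apply Lemma \ref{length}.
\end{proof}

For the lower bound we fix the following data.

\begin{itemize}
\item[$(*)$] $R$ is a localization of a subalgebra $k[x_1,\dots,x_d,y_1,\dots,y_m]$, and $0\ne c\in\m$. For each $j$ there is a polynomial $g_j\in k[X_1,\dots,X_d,Y]$ such that $g_j(x,y_j)=0$ and $\gamma_j:=(\partial g_j/\partial Y)(x,y_j)$ divides $c$ in $R$.
\end{itemize}

Let $K$ be the fraction field of $R$. Since $\gamma_j\ne0$, the elements $x_1,\dots,x_d$ form a separating transcendence basis of $K/k$. So there is a unique $k$-algebra homomorphism $K\to K[[z_1,\dots,z_d]]$ which is the identity modulo $(z)$ and sends $x_i$ to $x_i+z_i$. We write it as $f\mapsto\sum_\beta\partial_\beta(f)z^\beta$, with $\beta\in\Z_{\ge0}^d$. Put
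\[
\varphi_\beta=c^{2|\beta|}\partial_\beta,\qquad B_q=\{0,1,\dots,q-1\}^d .
\]
The map $\varphi(f)=\sum_\beta\varphi_\beta(f)z^\beta$ is again a ring homomorphism, and $\varphi(x_i)=x_i+c^2z_i$. For $\beta\in B_q$, the operators $\partial_\beta$ and $\varphi_\beta$ are $K^q$-linear.

\begin{lem}\label{taylor}
We have $\varphi_\beta(R)\subseteq R$ for all $\beta$. Moreover, $\varphi_\beta(I_e^N)\subseteq I_e^N$ for all $\beta\in B_q$ and $N\ge1$.
\end{lem}

\begin{proof}
With a new variable $w$, Taylor expansion gives
\[
g_j(x+c^2z,\ y_j+\gamma_jw)=\gamma_j^2\bigl(w+w^2u(w)\bigr)+c^2h(z,w),
\]
where $u\in R[w]$ and $h\in(z)R[z,w]$. As $\gamma_j$ divides $c$, we may divide by $\gamma_j^2$. Hensel's lemma then gives a solution $w\in(z)R[[z]]$. The equation $g_j(x+c^2z,Y)=0$ has only one root in $K[[z]]$ that is congruent to $y_j$ modulo $(z)$, namely $\varphi(y_j)$. Hence $\varphi(y_j)=y_j+\gamma_jw\in R[[z]]$. A power series whose constant term is a unit is invertible, so $\varphi(R)\subseteq R[[z]]$.

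Let $\beta\in B_q$. Since $\varphi_\beta$ is an $R^q$-linear endomorphism of $R$, it preserves $Q^{[q]}$. If $f\in I_e$ and $b\in I$, then $\varphi_\beta(f)b^q=\varphi_\beta(fb^q)\in Q^{[q]}$. So $\varphi_\beta$ preserves $I_e$. The claim for $I_e^N$ follows from the Leibniz rule $\varphi_\beta(fg)=\sum_{\beta'+\beta''=\beta}\varphi_{\beta'}(f)\varphi_{\beta''}(g)$, in which $\beta',\beta''\in B_q$.
\end{proof}

\begin{lem}\label{descent}
Let $J$ be an ideal with $\varphi_\beta(J)\subseteq J$ for all $\beta\in B_q$, and let $\fb=\{g\in R\mid g^q\in J\}$. Then
\[
c^{2dq}J\subseteq\fb^{[q]}\subseteq J .
\]
\end{lem}

\begin{proof}
The second inclusion is clear. Let $f\in J$. The monomials $x^\alpha$ with $\alpha\in B_q$ form a basis of $K$ over $K^q$, so $f=\sum_{\alpha\in B_q}f_\alpha^qx^\alpha$ with $f_\alpha\in K$. Then
\[
\sum_{\beta\in B_q}\partial_\beta(f)z^\beta=\sum_{\alpha\in B_q}f_\alpha^q\,(x+z)^\alpha
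\]
in $K[z]$. Indeed, the two sides agree modulo $(z_1^q,\dots,z_d^q)$, and both have degree less than $q$ in each $z_i$. Substituting $z-x$ for $z$ and comparing coefficients, we obtain
\[
f_\alpha^q=\sum_{\beta\in B_q,\ \beta\ge\alpha}\binom{\beta}{\alpha}(-x)^{\beta-\alpha}\,\partial_\beta(f).
\]
Here $|\beta|\le dq$, so $c^{2dq}\partial_\beta(f)\in R\varphi_\beta(f)\subseteq J$. Therefore $(c^{2d}f_\alpha)^q\in J$. As $R$ is normal, $c^{2d}f_\alpha$ lies in $R$, and hence in $\fb$. Thus $c^{2dq}f=\sum_\alpha(c^{2d}f_\alpha)^qx^\alpha\in\fb^{[q]}$.
\end{proof}

The error $c^{2dq}$ is too large for the lemma to be useful with $J=I_e$. It does not grow with $N$ when we take $J=I_e^N$, and this gives the key estimate. Note that $p$ does not appear in its statement.

\begin{prop}\label{key}
Assume $(*)$, and assume that $\m^a\subseteq Q$. Put $C=2d^2a^{d-1}e(R/cR)$. For every $N\ge1$ there is an ideal $\fb$ with $\m^{aN}\subseteq\fb\subseteq\m$ such that
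\begin{enumerate}
\item $I\subseteq Q^{*\fb^{d/N}}$, and
\item $e(\fb)/N^d\le d!\,\delta(Q,I)+C/N$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\fb_e=\{g\in R\mid g^q\in I_e^N\}$. Since $Q^{[q]}\subseteq I_e$, we have $\m^{aN}\subseteq Q^N\subseteq\fb_e$. The ring $R/\m^{aN}$ is finite, so there is an ideal $\fb$ with $\fb_e=\fb$ for infinitely many $e$. From now on $e$ runs over these values. By Lemmas \ref{taylor} and \ref{descent},
\begin{equation}\label{sandwich}
c^{2dq}I_e^N\subseteq\fb^{[q]}\subseteq I_e^N .
\end{equation}

If $\fb=R$, then $I_e=R$, so $I^{[q]}\subseteq Q^{[q]}$. In this case the ideal $\m$ satisfies (1). It satisfies (2) because $e(\m)\le e(R/cR)$. So we may assume that $\fb\subseteq\m$. Then $I_e\ne R$.

To prove (1), fix one $e$. By \eqref{sandwich}, every valuation $\nu$ that is nonnegative on $R$ satisfies $q\,\nu(\fb)\ge N\nu(I_e)$. Hence, for every $q'=p^{e'}$,
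\[
\fb^{\lceil dqq'/N\rceil}\subseteq\overline{I_e^{\,dq'}} .
\]
Lemma \ref{BS} gives $c_0\ne0$, independent of $q'$, such that
\[
c_0\,\fb^{\lceil dqq'/N\rceil}\subseteq I_e^{[q']}\subseteq I_{e+e'} .
\]
This is (1).

To prove (2), put $n=\lfloor q/N\rfloor$ and $n'=\lceil 2dq/N\rceil$. For $f\in I_e$, \eqref{sandwich} gives
$(c^{n'}f)^N\in\fb^{[q]}\subseteq(\fb^n)^N$. So $c^{n'}f\in\overline{\fb^n}$, that is, $I_e\subseteq\overline{\fb^n}:c^{n'}$. Also $\m^{aq}\subseteq\fb^n$. By \eqref{colon},
\[
\ell(R/I_e)\ge\ell\bigl(R/\overline{\fb^n}\bigr)-\ell\bigl(R/(\overline{\fb^n},c^{n'})\bigr)
\ge\ell\bigl(R/\overline{\fb^n}\bigr)-n'\,\ell\bigl(R/(\m^{aq},c)\bigr).
\]
Since $R$ is analytically unramified, $\ell(R/\overline{\fb^n})/n^d$ tends to $e(\fb)/d!$. Divide by $q^d$ and let $q\to\infty$. By Lemma \ref{length},
\[
\delta(Q,I)\ge\frac{e(\fb)}{d!\,N^d}-\frac{2d}{N}\cdot\frac{a^{d-1}e(R/cR)}{(d-1)!}.
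\]
This is (2).
\end{proof}

We return to characteristic zero. The next lemma makes Theorem \ref{HYthm} uniform over ideals of bounded colength.

\begin{lem}\label{lift}
Let $R$ be a complex singularity, and let $Q\subseteq I$ be $\m$-primary ideals. Fix $n\ge1$ and a rational number $t>0$. For general $\xi$, the following holds. For every ideal $\fb$ of $R_\xi$ with $\m_\xi^n\subseteq\fb\subseteq\m_\xi$, there is an $\m$-primary ideal $\fa$ of $R$ such that
\begin{enumerate}
\item $e(\fa)=e(\fb)$,
\item $\mu\bigl(\omega_R/\J(\omega_R,\fa^t)\bigr)=\mu\bigl(\omega_{R_\xi}/\tau(\omega_{R_\xi},\fb^t)\bigr)$, and
\item $I\cdot\J(\omega_R,\fa^t)\subseteq Q\omega_R$ if and only if $I_\xi\cdot\tau(\omega_{R_\xi},\fb^t)\subseteq Q_\xi\omega_{R_\xi}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\m_A$ be the ideal of the section of $X_A$. After localizing $A$, the algebra $\Gamma=\mathcal O(X_A)/\m_A^n$ is a finite free $A$-module. Let $\mathcal H$ be the Hilbert scheme of ideals of $\Gamma$ contained in $\m_A$. It is closed in a finite union of Grassmannians, so it is of finite type over $A$. An ideal $\fb$ as in the statement is a closed point of $\mathcal H$ with residue field $k(\xi)$.

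Let $\Spec B\subseteq\mathcal H$ be an integral affine locally closed subscheme which dominates $\Spec A$. Extend the inclusion $A\subset\C$ to an embedding $B\subset\C$. The universal ideal over $B$ then gives an $\m$-primary ideal $\fa\subset R$. It is a model of $\fa$ on $X_A\otimes_AB$, and its reduction at a closed point of $\Spec B$ is the ideal represented by that point. By Theorem \ref{HYthm} and generic freeness, (1)--(3) hold for this $\fa$ at all closed points of a dense open subset of $\Spec B$.

By Noetherian induction, $\mathcal H$ is a finite union of integral locally closed subsets of two kinds. On a subset of the first kind, the conclusion holds at every closed point. A subset of the second kind does not dominate $\Spec A$. It suffices to remove from $\Spec A$ the closures of the images of the subsets of the second kind.
\end{proof}

Every complex singularity admits data as in $(*)$. Indeed, choose a transcendence basis $x_1,\dots,x_d$ in the coordinate ring of an affine variety with local ring $R$, and choose generators $y_j$ of that coordinate ring. Let $g_j$ be the minimal polynomial of $y_j$ over $\C(x)$, with denominators cleared. Let $c$ be a nonzero multiple of $\prod\gamma_j$ lying in $\m$. These data reduce to data $(*)$ on $R_\xi$ for general $\xi$, and $e(R_\xi/cR_\xi)=e(R/cR)$. If $\m^a\subseteq Q$, then also $\m_\xi^a\subseteq Q_\xi$. Therefore
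\begin{equation}\label{unif}
\text{the constant $C$ of Proposition \ref{key} is the same for all general $\xi$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{drop}]
The modules $\J(\omega_R,\fa^t)$ decrease with $t$, so we may restrict to rational $t$ in the definition of $v(Q,I)$. Suppose that $I\cdot\J(\omega_R,\fa^t)\subseteq Q\omega_R$. By Theorem \ref{HYthm} and \eqref{crit}, we have $I_\xi\subseteq Q_\xi^{*\fa_\xi^t}$ for general $\xi$. Proposition \ref{upper} gives $\delta_\xi\le t^de(\fa)/d!$. This proves the upper bound.

For the lower bound, fix $a$ with $\m^a\subseteq Q$ and fix $N$. Take $\xi$ general enough for \eqref{unif} and for Lemma \ref{lift} with $n=aN$ and $t=d/N$. Let $\fb\subset R_\xi$ be given by Proposition \ref{key}, and let $\fa\subset R$ be given by Lemma \ref{lift}. By \eqref{crit} and Lemma \ref{lift}(3), we have $I\cdot\J(\omega_R,\fa^{d/N})\subseteq Q\omega_R$. Hence
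\[
v(Q,I)\le(d/N)^de(\fb)\le d^d\,(d!\,\delta_\xi+C/N).
\]
Take the lower limit in $\xi$, and then let $N\to\infty$.

If $I\cdot\pi_*\omega_Y\subseteq Q\omega_R$, then every pair $(\fa,t)$ is allowed in the definition, so $v(Q,I)=0$. Otherwise $v(Q,I)\ge\varepsilon$ by Proposition \ref{pos}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Fix a parameter ideal $Q\subsetneq\m$, and fix $a$ with $\m^a\subseteq Q$. Again we may restrict to rational $t$.

Let $(\fa,t)$ satisfy $r:=\mu(\omega_R/\J(\omega_R,\fa^t))\ge1$. For general $\xi$, Theorem \ref{HYthm} shows that
\[
W=\tau(\omega_{R_\xi},\fa_\xi^t)+\m_\xi\omega_{R_\xi}
\]
has colength $r$ in $\omega_{R_\xi}$. Let $I\supseteq Q_\xi$ correspond to $W$ under \eqref{dual}. Then $\ell(I/Q_\xi)=r$, and $I\subseteq Q_\xi^{*\fa_\xi^t}$ by \eqref{crit}. By Theorem \ref{ST}(1) and Proposition \ref{upper},
\[
s(\omega_{R_\xi})\le\frac{\delta(Q_\xi,I)}{r}\le\frac{t^de(\fa)}{d!\,r}.
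\]
This proves the upper bound.

Now fix $N$. Take $\xi$ general enough for \eqref{unif} and for Lemma \ref{lift} with $n=aN$ and $t=d/N$; part (3) of that lemma is not needed here. By Theorem \ref{ST}(1), there is an ideal $I$ of $R_\xi$ with
\[
Q_\xi\subsetneq I\subseteq Q_\xi:\m_\xi,\qquad \delta(Q_\xi,I)=r\,s(\omega_{R_\xi}),\qquad r=\ell(I/Q_\xi)\ge1.
\]
This ideal need not come from characteristic zero, but Proposition \ref{key} applies to it with the same constant $C$. Let $\fb$ be the resulting ideal, and let $W$ correspond to $I$ under \eqref{dual}. By \eqref{crit}, $\tau(\omega_{R_\xi},\fb^{d/N})\subseteq W$. Since $W$ contains $\m_\xi\omega_{R_\xi}$ and has colength $r$, we get
\[
\mu\bigl(\omega_{R_\xi}/\tau(\omega_{R_\xi},\fb^{d/N})\bigr)\ge r.
\]
Lemma \ref{lift} now gives $\fa\subset R$ with $e(\fa)=e(\fb)$ and $\mu(\omega_R/\J(\omega_R,\fa^{d/N}))\ge r$. Therefore
\[
\hvol(\omega_R)\le\frac{(d/N)^de(\fb)}{r}\le d^d\Bigl(d!\,s(\omega_{R_\xi})+\frac CN\Bigr).
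\]
Take the lower limit in $\xi$, and then let $N\to\infty$.

(2) By (1), the conditions (b), (c) and (d) are equivalent. Since $R$ is normal and Cohen--Macaulay, it is rational if and only if $\pi_*\omega_Y=\omega_R$. If this holds, then $\hvol(\omega_R)\ge\varepsilon/\mu(\omega_R)$ by Proposition \ref{pos}. If it fails, then $\J(\omega_R,\m^t)\ne\omega_R$ for all $t>0$, so $\hvol(\omega_R)=0$.

(3) Here $R$ is klt and $\omega_R\cong R$. So $\mu(\omega_R/\J(\omega_R,\fa^t))$ is $1$ for $t\ge\operatorname{lct}(\fa)$ and $0$ otherwise. Thus $\hvol(\omega_R)=\inf_\fa\operatorname{lct}(\fa)^de(\fa)$. This infimum equals $\hvol(R)$ by \cite[Theorem 27]{Liu}.

(4) This is shown in Example \ref{ver} below.
\end{proof}

\begin{rem}
Let $R$ be klt, and let $R'$ be its index one cover, of degree $r$. Then $R'$ is Gorenstein and rational. We have $\hvol(R')=r\,\hvol(R)$ by \cite{XZ1}, and $s(R'_\xi)=r\,s(R_\xi)$ for general $\xi$ by \cite{CRST}. So the inequalities of Theorem \ref{main}(1) also hold with $\hvol(R)$ and $s(R_\xi)$ in place of $\hvol(\omega_R)$ and $s(\omega_{R_\xi})$.
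\end{rem}

\begin{proof}[Proof of Corollary \ref{gap}]
Let $T$ be the affine space over $\Z$ that parametrizes $\binom{n+D}{n}$-tuples of polynomials of degree at most $D$ without constant term. Every ring in the statement is obtained from the fibre at a closed point of $T$ by a finite extension of the ground field.

Let $\Spec A\subseteq T$ be integral, affine and locally closed, with $A$ of characteristic zero. Embed $A$ in $\C$, and let $R$ be the local ring at the origin of the complex fibre. There are four cases.
\begin{itemize}
\item If $R$ is not normal or not Cohen--Macaulay, the same is true of $R_\xi$ for general $\xi$. Then $R_\xi$ is not $F$-rational.
\item If $R$ is normal of dimension at most one, then $R_\xi$ is regular for general $\xi$, and $s(\omega_{R_\xi})=1$.
\item If $R$ is a complex singularity that is not rational, then $R_\xi$ is not $F$-rational for general $\xi$, by \cite{Sm}.
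\item If $R$ is a rational complex singularity, then $s(\omega_{R_\xi})$ has a positive lower bound for general $\xi$, by Theorem \ref{main}.
\end{itemize}
By Noetherian induction, $T$ is a finite union of locally closed subsets, each of which either satisfies the conclusion with some $\varepsilon>0$ or lies over a single prime. Take the least of these $\varepsilon$, and take $p_0$ larger than these primes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{zero}]
(1) As $R$ is rational, $W=\J(\omega_R,\fa^t)$ has finite colength. Choose a parameter ideal $Q$ with $Q\omega_R\subsetneq W$, and let $I$ correspond to $W$ under \eqref{dual}. Then $v(Q,I)\le t^de(\fa)$. By Theorem \ref{ST}(1), $\delta_\xi\ge\ell(\omega_R/W)\,s(\omega_{R_\xi})$ for general $\xi$. Combine the upper bound of Theorem \ref{drop} with the lower bound of Theorem \ref{main}(1).

(2) By Theorem \ref{main}(1) and Theorem \ref{ST}(3),
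\[
\frac{\hvol(\omega_R)}{d!}\ge\limsup_\xi s(\omega_{R_\xi})\ge\liminf_\xi s(\omega_{R_\xi/fR_\xi})\ge\frac{\hvol(\omega_{R/fR})}{(d-1)!\,(d-1)^{d-1}}.\qedhere
\]
\end{proof}

\begin{eg}\label{ver}
Let $R$ be the local ring at the vertex of the $n$-th Veronese subring of $\C[y_1,\dots,y_d]$, with $n\ge d\geq 2$. The module $\omega_R$ is spanned by the monomials $y^u$ with $u\in\Z_{>0}^d$ and $n\mid|u|$. It is minimally generated by the $\binom{n-1}{d-1}$ monomials with $|u|=n$. The blow-up of $\m$ is a log resolution, and it gives $\J(\omega_R,\m)=\m\omega_R$. Since $e(\m)=n^{d-1}$, we get
\[
\frac{\hvol(\omega_R)}{d!}\le\frac{n^{d-1}}{d!\,\binom{n-1}{d-1}}\longrightarrow\frac1d\qquad(n\to\infty).
\]

We claim that $s(\omega_{R_\xi})\ge1/d$. An ideal $I$ as in Theorem \ref{ST}(1) gives a subspace $L=I/Q$ of the socle of $H^d_\m(R_\xi)$. The module $I^{[q]}/Q^{[q]}$ is the submodule generated by the $e$-th Frobenius image of $L$. Replacing $L$ by its initial subspace for a monomial order preserves $\dim L$ and does not increase the length of this submodule. So we may assume that $L$ is spanned by monomials $y^{-u}$ with $u\in S$, where $S\subset\Z_{>0}^d$ and $|u|=n$ for all $u\in S$. The submodule then has a basis consisting of the $y^{-w}$ with $n\mid|w|$ and $0<w\le qu$ for some $u\in S$. Its length divided by $q^d$ tends to $V/n$, where $V$ is the volume of $\bigcup_{u\in S}\prod_j[0,u_j]$.

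For each $i$, this union contains the boxes $[0,u_i]\times\prod_{j\ne i}(u_j-1,u_j]$, $u\in S$. These are pairwise disjoint, so $V\ge\sum_{u\in S}u_i$. Averaging over $i$ gives $V/n\ge|S|/d$, which proves the claim.

Thus $s(\omega_{R_\xi})$ and $\hvol(\omega_R)/d!$ both tend to $1/d$ as $n\to\infty$. This proves Theorem \ref{main}(4). For $d=2$ it agrees with the value $s(\omega)=1/2$ found in \cite{San}. In contrast, $s(R_\xi)=1/n$ and $\hvol(R)=d^d/n$ tend to zero, while the multiplicity and the type tend to infinity.
\end{eg}

\section{Questions}

Theorem \ref{main} confines the limit points of $s(\omega_{R_\xi})$ to an interval whose endpoints have ratio $d^d$. Our argument retains only the integral closures of powers of the ideals $I_e$, so it cannot locate them more precisely.

\begin{ques}
Does $\lim_\xi s(\omega_{R_\xi})$ exist for every rational singularity?
\end{ques}

At a smooth point, $s(\omega)=1$ and $\hvol(\omega)=d^d$. So the constant in our lower bound can be improved by a factor of at most $d!$.

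\begin{ques}
Is $\liminf_\xi s(\omega_{R_\xi})\ge\hvol(\omega_R)/d^d$ for every rational singularity?
\end{ques}

For a klt singularity, the normalized volume has a unique minimizer \cite{XZ1}. It would be interesting to have a counterpart for rational singularities, where no boundary divisor is available.

\begin{ques}
Is the infimum defining $\hvol(\omega_R)$ attained by a graded sequence of ideals? Does such a sequence give a distinguished degeneration of $R$ to a graded singularity?
\end{ques}

Finally, Theorem \ref{drop} shows that a drop from a parameter ideal either tends to zero or stays bounded away from zero. The stability in Lemma \ref{taylor} holds for $I^{[q]}:J^{[q]}$ with arbitrary ideals $I\subseteq J$. What is missing in that generality is a substitute for Theorem \ref{HYthm}.

\begin{ques}
Let $I\subseteq J$ be $\m$-primary ideals of a complex singularity. If the lower limit of $\ehk(I_\xi)-\ehk(J_\xi)$ is zero, is the upper limit also zero?
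\end{ques}

\end{document}
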